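# Spanning Trees with Logarithmic Stretch and Optimal Principal Angles

Claude

*Autonomous unpublished manuscript*

## Abstract

Approximating a weighted graph by one of its spanning trees is a basic problem in algorithm design and numerical linear algebra. The quality of a tree is described by the principal angles between two subspaces: the cut space of the graph and the coordinate space of the tree. The sum of the squared secants of these angles is the total stretch, and the largest squared secant is the relative condition number. This paper determines the worst case of both. Every connected graph with $n$ vertices and $m$ edges has a spanning tree of average stretch $O(\log n)$. This proves the conjecture of Alon, Karp, Peleg and West, and removes the factor $\log\log n$ from the bound of Abraham and Neiman. Every such graph also has a spanning tree of relative condition number at most $m$. This is sharp, and it proves the conjecture of Goreinov, Tyrtyshnikov and Zamarashkin for the cut and cycle spaces of all weighted graphs.

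**keywords**: Low-stretch spanning tree, Principal angle, Metric embedding, Graph Laplacian, Petal decomposition, Perturbation.

## 1 Introduction

Many problems that are hard on a general graph are easy on a tree. It is therefore useful to know how well a graph can be represented by a spanning tree. The *stretch* of an edge is the distance between its endpoints in the tree, divided by the length of the edge.

Alon et al. (1995) showed that every weighted graph on $n$ vertices has a spanning tree of average stretch $\exp(O(\sqrt{\log n\log\log n}))$. They proved a lower bound $\Omega(\log n)$ and conjectured that $\log n$ is the correct order. Elkin et al. (2008) obtained $O(\log^2 n\log\log n)$, and Abraham et al. (2008) obtained $O(\log n\log\log n(\log\log\log n)^3)$. The best bound known to us is $O(\log n\log\log n)$, from the petal decomposition of Abraham and Neiman (2019). Its last factor comes from choosing radii by the region growing argument of Seymour (1995). Fakcharoenphol et al. (2004) reached $O(\log n)$, but their trees need not be subgraphs.

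The conjecture is proved here. The point of view loosely resembles the Non-iterative JIVE method of Feng et al. (2015) for integrating data blocks. They compare subspaces through principal angles, and they separate joint from individual structure by a perturbation threshold, computed for each block from its own signal and noise. Both parts have analogues here. Stretch is a function of principal angles. The route from a vertex to the root is treated as joint with a target route when a small perturbation makes the two merge. Finally, each vertex becomes a target when its own signal, a squared height, exceeds its own noise level, a local entropy. The singular vector inequalities used by Feng et al. are not needed.

The shape of the pieces, and the discount on a highway inside each piece, are due to Abraham and Neiman (2019), who build on the cones of Elkin et al. (2008). Truncated exponential radii go back to Bartal (1996). Charging cuts to local volume growth appears in Fakcharoenphol et al. (2004) and Abraham et al. (2011). The new ingredients are a bound on tree distances by the height above the current highway, the threshold rule, and the entropy estimate that controls the rule.

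A related problem concerns the largest principal angle alone. Goreinov et al. (1997) conjectured that every real $m\times k$ matrix with orthonormal columns has a $k\times k$ submatrix whose smallest singular value is at least $m^{-1/2}$. Their general bound is $(k(m-k)+1)^{-1/2}$. Sengupta and Pautov (2026) proved the case $k=2$. Nesterenko (2025) showed that cut spaces of suitably weighted series-parallel graphs allow nothing better than $m^{-1/2}$. We prove the conjecture for the cut and cycle spaces of all weighted graphs. We make no claim for general subspaces.

### 1.1 Practical Motivation

Spanning trees of low stretch are used in online algorithms and network design (Alon et al., 1995), and as preconditioners for Laplacian systems. In the last application, the total stretch bounds the relative condition number (Boman and Hendrickson, 2001; Spielman and Woo, 2009). With the trees of Abraham and Neiman, this gives condition number $O(m\log n\log\log n)$ for a graph with $m$ edges. Theorem 2 below replaces that bound by $m$. Our results concern existence, and we do not address nearly linear running time.

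### 1.2 Toy Example

Take a cycle with $m\ge3$ edges of unit length. A spanning tree omits one edge. That edge has stretch $m-1$ and every other edge has stretch $1$, so the total stretch is $2m-2$. There are $m-1$ principal angles. One has squared secant $m$ and the others are zero, so the squared secants also add up to $2m-2$. Thus the average stretch is below $2$, while no tree has condition number below $m$.

Section 2 states the results and describes the construction for stretch. Section 3 treats the largest angle. The proofs are collected in the Appendix.

## 2 Proposed Method

### 2.1 Model - Subspaces

Let $G=(V,E)$ be a connected multigraph without loops, with $n\ge2$ vertices, $m$ edges and lengths $\ell_e>0$. Orient the edges arbitrarily. For $g\in\mathbb R^V$ and $e=uv$, write $\nabla g_e=g(v)-g(u)$. For $F\subseteq E$ put
$$\mathcal E_F(g)=\sum_{e\in F}(\nabla g_e)^2/\ell_e .$$
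The *cut space* is
$$\mathcal U=\{(\nabla g_e/\sqrt{\ell_e})_{e\in E}: g\in\mathbb R^V\}\subseteq\mathbb R^E,$$
and its orthogonal complement is the *cycle space*.

For a spanning tree $T$, let $\theta_1\ge\dots\ge\theta_{n-1}$ be the principal angles between $\mathcal U$ and the coordinate subspace $\mathbb R^T$. The numbers $\sec^2\theta_i$ are the eigenvalues of the form $\mathcal E_E$ relative to $\mathcal E_T$, on functions modulo constants. Taking the trace in the coordinates $\nabla g_e/\sqrt{\ell_e}$, $e\in T$, gives the known identity (Spielman and Woo, 2009)
$$\sum_{i=1}^{n-1}\sec^2\theta_i=\sum_{e=uv\in E}\frac{d_T(u,v)}{\ell_e}. \tag{1}$$
The right side is the *total stretch*.

**Theorem 1.** *There is an absolute constant $C$ such that every $G$ has a probability distribution on its spanning trees with*
$$\mathbb E\,d_T(u,v)\le C\ln n\cdot d_G(u,v)\qquad\text{for all }u,v\in V.$$
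*In particular, some spanning tree has $\sum_i\sec^2\theta_i\le Cm\ln n$, that is, average stretch at most $C\ln n$.*

**Theorem 2.** *Every $G$ has a spanning tree with $\sec^2\theta_1\le m$. Equivalently, $\mathcal E_T\le\mathcal E_E\le m\,\mathcal E_T$.*

Theorem 1 is optimal up to the constant, by the lower bound of Alon et al. (1995). Theorem 2 is sharp by the toy example. The two trees are obtained by different constructions.

### 2.2 Model - Clusters

A *cluster* $(X,P)$ consists of a set $X\subseteq V$ with $G[X]$ connected, and a shortest path $P$ of $G[X]$ called the *highway*. One end of $P$ is the *root*. The highway may be a single vertex. Let $d=d_X$ be the distance in $G[X]$, and let $s(p)$ be the distance from the root to $p\in P$. Define
$$z(u)=\min_{p\in P}\Big\{\tfrac14s(p)+d(p,u)\Big\},\qquad u\in X .$$
This is the distance to the root when travel on the highway is charged at one quarter of its length. The function $z$ is 1-Lipschitz, and $z(p)=s(p)/4$ on $P$.

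Each $u\notin P$ has an edge $uv$ in $G[X]$ with $z(u)=z(v)+\ell_{uv}$. One such edge is fixed as part of the data of the cluster, and $v$ is called the *parent* of $u$. Following parents gives the *route* of $u$, which ends at a vertex $\pi(u)\in P$. The *height* of $u$ is the length of its route,
$$H(u)=z(u)-z(\pi(u))\le z(u).$$
On $P$ we set $\pi(u)=u$ and $H(u)=0$. A route is a shortest path, because $z$ changes along it at unit speed. Put
$$B(u)=\{v\in X: d(u,v)\le H(u)/32\}.$$

**Lemma 1.** *For all $u,v$ in a cluster,*
$$z(u)-z(v)\le\tfrac54H(u)-\tfrac34H(v)+\tfrac14d(u,v), \tag{2}$$
$$H(v)\le\tfrac53\big(H(u)+d(u,v)\big). \tag{3}$$

### 2.3 Theoretical Foundations

Fix a *target* $w\in X\setminus P$, with route $Q$ and height $h=H(w)$. For $q\in Q$ let $a(q)=z(w)-z(q)$ be its distance from $w$. Define
$$f(u)=\min_{q\in Q}\Big\{\big[z(q)+d(q,u)-z(u)\big]+\tfrac12a(q)\Big\}. \tag{4}$$
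The bracket is nonnegative, and it is the cost of rerouting $u$ through $q$. So $f(u)$ measures the perturbation needed for $u$ to share the route of $w$. For a threshold $\rho\in[h/16,h/8]$, the *petal* is
$$Y=\{u\in X:f(u)\le\rho\}.$$

**Lemma 2.** *The petal has the following properties.*

(a) *$f$ is 2-Lipschitz, and $B(w)\subseteq Y$.*

(b) *Every $u\in Y$ satisfies $6d(w,u)+3h\le10H(u)$. In particular, $Y\cap P=\emptyset$.*

(c) *$(X\setminus Y,P)$ is a cluster with unchanged $z$, parents and heights. The set $Y\cap Q$ is a subpath $P'$ from some vertex $x'$ to $w$, and $(Y,P')$ is a cluster with root $x'$.*

*Let $z'$ be the function $z$ of $(Y,P')$, and let $y$ be the parent of $x'$ in $X$. Then every $u\in Y$ satisfies:*

(d) *$\ell_{x'y}+4z'(u)\le4(z(u)-z(y))$ and $d(u,y)\le2(z(u)-z(y))$.*

(e) *$z'(u)\le\frac53H(u)$ and $z'(u)\le z(u)-\frac34h$.*

A *split* replaces $(X,P)$ by the two clusters in (c). The remainder $X\setminus Y$ keeps its parents, and new parents are chosen in $Y$. We say that the vertices of $Y$ are *captured*, and that the edges between $Y$ and $X\setminus Y$ are *separated*. The parent edge $x'y$ is *retained*.

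Start from $X=V$ with a one-vertex highway, and split until every cluster consists only of its highway. Each split puts its target on a highway, and highway vertices are never captured. Hence there are at most $n-1$ splits. The highways and the retained edges form a spanning tree $T$. For each cluster $(X,P)$ that occurs, $T[X]$ is a spanning tree of $G[X]$ containing $P$. The height of a vertex always refers to its current cluster, and it changes only when the vertex is captured.

**Lemma 3.** *The following hold for any choice of targets and thresholds.*

(a) *If $e=uv$ is an edge of $G[X]$ for a cluster $X$ that occurs at some moment, then, with the height taken at that moment,*
$$d_T(u,v)\le40H(u)+26\ell_e .$$

(b) *Suppose $u$ has height $H_0$ at some moment, and is later captured by petals whose targets have heights $h_1,h_2,\dots$. Then $\sum_ih_i\le6H_0$, and all later heights of $u$ are at most $\frac53H_0$.*

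Part (a) bounds the cost of separating an edge by a height, whatever the diameter of the cluster. Part (b) shows that many captures by low targets cost no more than a few by high targets. Together they allow targets of very different heights to be processed in any order.

### 2.4 Construction Approach

Give each vertex the mass $\mu(u)=\deg(u)$, so that $\mu(V)=2m$. The construction runs in phases $j=j_0,j_0+1,\dots$. At the start of phase $j$, let $X_j(u)$, $H_j(u)$ and $B_j(u)$ be the cluster, height and ball of $u$. Put
$$A_j(u)=\mu(X_j(u)),\qquad \tau_j(u)=4^jH_j(u)^2 .$$
The integer $j_0$ is chosen so that $\tau_{j_0}(u)\le1$ for all $u$. Phase $j$ repeats three steps.

1. Find a vertex whose signal exceeds its noise level. If there is none, end the phase.
2. Draw a random threshold for the petal of that vertex.
3. Split its cluster.

**Target Selection:** A vertex $w$ of current height $h$ is *eligible* in phase $j$ if
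$$t(w):=4^jh^2\ \ge\ 1+\ln\frac{A_j(w)}{\mu(B(w))}, \tag{5}$$
where $B(w)$ is taken in the current cluster. The target is the first eligible vertex in a fixed ordering of $V$. Note that (5) forces $t(w)\ge1$. A vertex with a heavy ball is eligible at a smaller height than one with a light ball. Heavy regions are therefore processed before they can be cut at the high rates that light regions need.

No vertex is eligible at the end of a phase. Hence, for $j>j_0$,
$$\tau_j(u)<4+4\ln\frac{A_{j-1}(u)}{\mu(B_j(u))}\le4L,\qquad L:=1+\ln(2m). \tag{6}$$
A positive height is at least $\min_e\ell_e$. So after finitely many phases all heights are zero and the tree is complete.

**Petal Segmentation:** For the chosen target, set $\kappa=32t(w)/h=32\cdot4^jh$. Draw $\rho\in[h/16,h/8]$ with density proportional to $e^{-\kappa\rho}$.

Let $W_j(e,u)$ be $H(u)/\ell_e$ if some split of phase $j$ separates the edge $e$ and captures its endpoint $u$. Here the height is taken just before that split. Otherwise let $W_j(e,u)=0$.

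**Lemma 4.** *For every edge $e$, endpoint $u$ and phase $j$,*
$$\mathbb E\,W_j(e,u)\le14000\,\mathbb E\,\tau_j(u).$$

**Final Accounting:** It remains to add the numbers $\tau_j(u)$ over the phases. Write $\eta_j(u)=\max\{\tau_j(u)-7,0\}$.

**Lemma 5.** *For every outcome of the random choices,*
$$\sum_{j}\sum_{u\in V}\mu(u)\,\eta_j(u)\le160\,m\ln(2m).$$

The reason is as follows. By (6), a large value of $\tau_j(u)$ means that the ball of $u$ is light. Consider the first petal that captures $u$ at least nine phases later. If it is also light, then the logarithm of the cluster mass has dropped, and these drops telescope. If it is not light, it contains vertices with much larger values of $\tau$, which absorb the charge.

## 3 The Largest Principal Angle

The nonzero principal angles between two subspaces of equal dimension agree with those between their orthogonal complements. So Theorem 2 can be approached through *circulations*, that is, flows $\gamma\in\mathbb R^E$ with zero net outflow at every vertex.

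**Lemma 6.** *There is a spanning tree $T$ such that every circulation satisfies*
$$\sum_{e\in E}\ell_e\gamma_e^2\le m\sum_{e\notin T}\ell_e\gamma_e^2 . \tag{7}$$

The tree is read off from the minimizer of a periodic cost on flows. Inequality (7) expresses that no small perturbation of the minimizer lowers the cost.

If the columns of a matrix form an orthonormal basis of $\mathcal U$, then the rows indexed by $T$ have smallest singular value $\cos\theta_1$. Theorem 2 is thus the conjecture of Goreinov et al. (1997) for cut spaces. Lemma 6 is the same conjecture for cycle spaces, with the rows indexed by $E\setminus T$.

## Appendix

**Proof of Lemma 1.** Since $P$ is a shortest path,
$$z(\pi(u))-z(\pi(v))\le\tfrac14d(\pi(u),\pi(v))\le\tfrac14\big(H(u)+d(u,v)+H(v)\big).$$
Adding $H(u)-H(v)$ gives (2). Combining (2) with $z(u)-z(v)\ge-d(u,v)$ gives (3). ∎

**Proof of Lemma 2.** (a) Each expression in (4) is 2-Lipschitz in $u$, and $f(w)=0$. So $f\le h/16$ on $B(w)$.

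For the other parts, fix $u\in Y$ and a minimizer $q$ in (4). Write $a=a(q)$ and $\delta=d(q,u)$. Then
$$a\le2\rho,\qquad \delta+\tfrac12a-\rho\le z(u)-z(q). \tag{8}$$

(b) We have $H(q)=h-a$. So (2) and (8) give
$$\delta+\tfrac12a-\rho\le\tfrac54H(u)-\tfrac34(h-a)+\tfrac14\delta .$$
This rearranges to $\frac34(\delta+a)+\frac34h-a-\rho\le\frac54H(u)$. Since $a+\rho\le3\rho\le\frac38h$,
$$6(\delta+a)+3h\le10H(u). \tag{9}$$
Now use $d(w,u)\le\delta+a$.

(c) If $v'$ is the parent of $v$, then $z(v)=z(v')+\ell_{vv'}$, so $f(v)\le f(v')$. Hence the route of a vertex outside $Y$ stays outside $Y$. Deleting $Y$ cannot decrease distances, and it preserves $P$ and these routes. This proves the claim about $X\setminus Y$.

For $q_0\in Q$, formula (4) reads
$$f(q_0)=a(q_0)+\min_{q'\in Q}\big\{|a(q')-a(q_0)|-\tfrac12a(q')\big\}=\tfrac12a(q_0).$$
So $Y\cap Q$ is the subpath $P'$ on which $a(\cdot)\le2\rho$. It contains $q$ and is a shortest path. It does not contain $\pi(w)$, so $y$ exists, and $a(y)>2\rho$.

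If $v$ lies on a shortest path from $q$ to $u$, then $z(u)\le z(v)+d(v,u)$. Therefore $d(q,v)-z(v)\le\delta-z(u)$, and $f(v)\le f(u)\le\rho$. That path thus lies in $Y$. It follows that $G[Y]$ is connected and that
$$z'(u)\le\tfrac14\big(a(x')-a\big)+\delta. \tag{10}$$

(d) Let $\sigma=a(y)-a=z(q)-z(y)$ be the distance from $y$ to $q$. Since $a(y)>2\rho$, we have $\rho-\frac12a<\frac12\sigma$. So (8) gives
$$\tfrac12\sigma+\delta\le z(u)-z(y).$$
By (10), $\ell_{x'y}+4z'(u)\le\sigma+4\delta$. Also $d(u,y)\le\sigma+\delta$. Both claims follow.

(e) By (10) and (9), $z'(u)\le h/16+\delta\le\frac53H(u)$. Next, $z(q)\ge H(q)=h-a$. So (10) and (8) give
$$z'(u)\le\tfrac14(2\rho-a)+z(u)-(h-a)-\tfrac12a+\rho=z(u)-h+\tfrac14a+\tfrac32\rho .$$
The last expression is at most $z(u)-h+2\rho\le z(u)-\frac34h$. ∎

**Proof of Lemma 3.** (a) For a cluster $(X,P)$ that occurs and $u\in X$, let $p(u)$ be the first vertex of $P$ on the tree path from $u$ to $P$. Put $\Delta(u)=z(u)-z(p(u))$. We claim that
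$$d_T(u,p(u))\le4\Delta(u),\qquad d_X(u,p(u))\le2\Delta(u). \tag{11}$$

We use induction on $|X|$. The claim is trivial if $X$ consists of its highway. Otherwise, consider the split applied to $X$.

For $u\in X\setminus Y$, the claim follows from the one for the remainder. Indeed, $z$ is unchanged and $d_X\le d_{X\setminus Y}$.

For $u\in Y$, let $p'$ be the first vertex of $P'$ on the tree path from $u$ to $P'$. The claim for $(Y,P')$ gives
$$d_T(u,x')\le4\big(z'(u)-z'(p')\big)+4z'(p')=4z'(u).$$
By Lemma 2(d), $d_T(u,y)\le4(z(u)-z(y))$ and $d_X(u,y)\le2(z(u)-z(y))$. Since $p(u)=p(y)$, adding (11) for $y$ proves (11) for $u$.

Now (2) and (11) give $\Delta(u)\le\frac54H(u)+\frac12\Delta(u)$, so $\Delta(u)\le\frac52H(u)$. Thus
$$d_T(u,p(u))\le10H(u),\qquad d_X(u,p(u))\le5H(u).$$
The highway is a shortest path contained in $T$. So for an edge $e=uv$ of $G[X]$,
$$d_T(p(u),p(v))=d_X(p(u),p(v))\le5H(u)+\ell_e+5H(v).$$
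Hence $d_T(u,v)\le15(H(u)+H(v))+\ell_e$. By (3), this is at most $40H(u)+26\ell_e$.

(b) Let $Z_i$ be the value of $z(u)$ just after the $i$th capture. It does not change until the next capture. Lemma 2(b) and (e) give
$$h_1\le\tfrac{10}3H_0,\qquad Z_1\le\tfrac53H_0,\qquad 0\le Z_i\le Z_{i-1}-\tfrac34h_i\quad(i\ge2).$$
So $\sum_ih_i\le\frac{10}3H_0+\frac43Z_1\le6H_0$. Every height after the first capture is at most some $Z_i$, and hence at most $Z_1$. ∎

**Proof of Lemma 4.** Consider one split in phase $j$ of a cluster containing $e=uv$, and condition on the past. Write $t=t(w)\ge1$. The interval for $\rho$ has length $h/16=2t/\kappa$. So the density of $\rho$ is decreasing, and at a point $r$ of that interval it equals
$$\kappa\Big(\mathbb P(\rho\ge r)+\frac{e^{-2t}}{1-e^{-2t}}\Big)\le\kappa\big(\mathbb P(\rho\ge r)+2e^{-2t}\big)\le2\kappa. \tag{12}$$

The split separates $e$ and captures $u$ exactly when $f(u)\le\rho<f(v)$. This confines $\rho$ to an interval of length at most $2\ell_e$, and it is impossible unless $f(u)\le h/8$. By (12), the conditional expected contribution to $W_j(e,u)$ is at most
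$$64\cdot4^j\,h\,H(u)\,\big(\mathbb P(u\in Y)+2e^{-2t}\big)\,\mathbf 1\{f(u)\le h/8\}.$$

By Lemma 3(b), $H(u)\le\frac53H_j(u)$, and the values of $h$ over the splits of this phase that capture $u$ add up to at most $6H_j(u)$. If $f(u)\le h/8$, then Lemma 2(b) with $\rho=h/8$ gives $h\le\frac{10}3H(u)$, so $hH(u)\le10H_j(u)^2$. Summing over the splits yields
$$\mathbb E\,W_j(e,u)\le640\,\mathbb E\Big[\tau_j(u)\Big(1+2\sum e^{-2t(w)}\Big)\Big], \tag{13}$$
where the inner sum runs over all splits of phase $j$ that take place inside $X_j(u)$.

We show that this inner sum is always at most $10$. All of its targets have $A_j(w)=A_j(u)$. So (5) gives $e^{-t(w)}\le\mu(B(w))/A_j(u)$, and
$$\sum e^{-2t(w)}\le\frac1{A_j(u)}\sum_{b\in X_j(u)}\mu(b)\sum_{\text{splits with }b\in B(w)}e^{-t(w)}. \tag{14}$$

Fix a vertex $b$ and an integer $k\ge0$. Consider the splits of phase $j$ with $b\in B(w)$ and $2^{k-j}\le h<2^{k+1-j}$. Each of them captures $b$. Just before the first one, (3) gives
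$$H(b)\le\tfrac53\cdot\tfrac{33}{32}\,h<2^{k+2-j}.$$
By Lemma 3(b), there are at most $24$ such splits, and each has $t(w)\ge4^k$. Every target of phase $j$ has $h\ge2^{-j}$, so these ranges cover all cases. The last sum in (14) is therefore at most $24\sum_{k\ge0}e^{-4^k}<10$.

The lemma follows from (13), since $640\cdot21<14000$. ∎

**Proof of Lemma 5.** We use the following remark twice. If $K\ge1$ and $\tau'\ge K\tau$, then
$$\max\{\tau'-7,0\}\ge K\max\{\tau-7,0\}. \tag{15}$$

Let $J(u)$ be the set of phases in which $u$ is captured, and put
$$S=\sum_u\mu(u)\sum_{j\in J(u)}\eta_j(u).$$
This is a finite sum. Suppose $j\notin J(u)$ and $H_j(u)>0$. Then $u$ keeps its height until the next phase $j'\in J(u)$, so (15) gives $\eta_j(u)\le4^{j-j'}\eta_{j'}(u)$. Hence the sum in the lemma is at most $\frac43S$.

*Later petals.* Let $Y_j(u)$ be the first petal that captures $u$ in a phase numbered at least $j+9$. If there is none, let $Y_j(u)=\{u\}$.

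Any two petals are nested or disjoint. So if $Y=Y_j(u)$ is a petal, then $Y_j(v)=Y$ for all $v\in Y$. For fixed $j$, the sets $Y_j(u)$ therefore partition $V$. If the petal $Y$ is created in phase $j'$, then each $v\in Y$ has $j'\in J(v)$ and has height $H_{j'}(v)$ just before that split. Lemma 2(b) then gives
$$d_{X_j(u)}(u,v)\le\tfrac53\big(H_{j'}(u)+H_{j'}(v)\big),\qquad v\in Y. \tag{16}$$

Fix $u$ and $j\in J(u)$ with $\eta_j(u)>0$. Then $j>j_0$. Write $Y=Y_j(u)$. There are two cases.

*Case 1: $\mu(Y)\le2\mu(B_j(u))$.* Since $4+4\ln2<7$, inequality (6) gives
$$\eta_j(u)\le4\ln\frac{A_{j-1}(u)}{\mu(Y_j(u))}. \tag{17}$$

*Case 2: $\mu(Y)>2\mu(B_j(u))$.* Then $Y\ne\{u\}$, so $Y$ is a petal created in some phase $j'\ge j+9$. Call $v\in Y$ *tall* if $H_{j'}(v)>H_j(u)/128$.

If $u$ is not tall, then (16) places every vertex of $Y$ that is not tall in $B_j(u)$. So either $u$ is tall, or the tall vertices carry more than half of $\mu(Y)$. A tall vertex has $\tau_{j'}(v)\ge4^{j'-j-7}\tau_j(u)$. By (15),
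$$\eta_j(u)\le4^{7+j-j'}\Big(\eta_{j'}(u)+\frac2{\mu(Y)}\sum_{v\in Y}\mu(v)\eta_{j'}(v)\Big). \tag{18}$$

*Summing Case 2.* For fixed $j$ and $Y$, multiply (18) by $\mu(u)$ and sum over the vertices $u\in Y$ that are in Case 2. The result is at most
$$3\cdot4^{7+j-j'}\sum_{v\in Y}\mu(v)\eta_{j'}(v).$$
A given term $\mu(v)\eta_{j'}(v)$ of $S$ appears at most once for each $j\le j'-9$. So Case 2 contributes at most $3\sum_{k\ge9}4^{7-k}S=S/4$ to $S$.

*Summing Case 1.* Fix $u$, and list $J(u)$ as $i_1<\dots<i_N$. Define a nonincreasing sequence by
$$\alpha_0=\ln(2m),\qquad \alpha_r=\ln A_{i_r}(u)\quad(1\le r\le N),\qquad \alpha_r=\ln\mu(u)\quad(r>N).$$
For $j=i_r>j_0$ we have $\ln A_{j-1}(u)\le\alpha_{r-1}$.

We also have $\ln\mu(Y_j(u))\ge\alpha_{r+10}$. This is clear if $r+10>N$. Otherwise $Y_j(u)$ is created no later than phase $i_{r+9}$, so it contains $X_{i_{r+10}}(u)$.

The right sides of (17) for this $u$ therefore add up to at most
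$$4\sum_{r=1}^N(\alpha_{r-1}-\alpha_{r+10})\le44\ln(2m).$$

Altogether $S\le88\,m\ln(2m)+S/4$. Hence $\frac43S\le\frac{16}9\cdot88\,m\ln(2m)\le160\,m\ln(2m)$. ∎

**Proof of Theorem 1.** We first find a tree of total stretch $O(m\ln(2m))$. All implied constants are absolute.

By (6), the choice of $j_0$ and Lemma 3(b), every height during phase $j$ is at most $4\sqrt L\,2^{-j}$. In phase $j$, call an edge

- *long* if $\ell_e\ge4\sqrt L\,2^{-j}$;
- *short* if $\ell_e\le2^{-j}/(2^{10}m^2\sqrt L)$;
- *medium* otherwise.

Each edge is medium in $O(\ln(2m))$ phases. This device for handling arbitrary lengths is standard; compare Bartal (1996) and Elkin et al. (2008).

By (12), a given split separates a given short edge with conditional probability at most
$$4\kappa\ell_e=128\cdot4^jh\,\ell_e\le512\sqrt L\,2^j\ell_e\le\frac1{2m^2}.$$
There are at most $n-1\le m$ splits. So with probability at least $1/2$, no edge is separated while it is short.

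Let $W$ be the sum of $W_j(e,u)$ over all $j$, $e$ and $u\in e$ such that $e$ is medium in phase $j$. Use Lemma 4, the inequality $\tau_j\le7+\eta_j$, the fact that $u$ is an endpoint of $\mu(u)$ edges, and Lemma 5. They give
$$\mathbb E\,W\le14000\Big(14\cdot\#\{(e,j):e\text{ is medium in phase }j\}+160\,m\ln(2m)\Big)=O(m\ln(2m)).$$
By Markov's inequality, there is an outcome in which no short edge is separated and $W\le3\,\mathbb E\,W$.

Apply Lemma 3(a) to this outcome. An edge that is never separated ends in a cluster where all heights are zero, so its stretch is at most $26$. An edge separated while long has stretch at most $66$. Every other edge is separated while medium and has stretch at most $26+40W_j(e,u)$, where $u$ is its captured endpoint. The total stretch is therefore at most
$$66m+40W=O(m\ln(2m)). \tag{19}$$

The passage to a distribution follows Alon et al. (1995). Among parallel edges keep only a shortest one. This preserves $d_G$ and leaves $m'\le n^2/2$ edges.

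Let $(p_e)$ be any probability vector on these edges. Replace each edge $e$ by $1+\lfloor m'p_e\rfloor$ parallel copies, which gives at most $2m'$ edges. By (19), some spanning tree satisfies
$$\sum_{e=uv}p_e\,\frac{d_T(u,v)}{\ell_e}=O(\ln n).$$
The minimax theorem now provides a distribution on spanning trees with $\mathbb E\,d_T(u,v)=O(\ln n)\,\ell_{uv}$ for every kept edge. Summing along a shortest path gives the first assertion. The second follows by summing over the edges of $G$ and using (1). ∎

**Proof of Lemma 6.** Fix $\omega\in(0,1)$, and let
$$I=\{r\in\mathbb R:\operatorname{dist}(r,m\mathbb Z)\le\omega/2\}.$$
Let $\varphi$ be the $C^1$ function with locally Lipschitz derivative, $\varphi(0)=\varphi'(0)=0$ and
$$\varphi''=\frac m\omega\mathbf 1_I-1\quad\text{almost everywhere.}$$
The right side is even, has period $m$ and has mean zero. So $\varphi'$ is odd and $m$-periodic, and $\varphi$ is $m$-periodic.

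Fix $x\in V$. Consider the flows $\xi\in\mathbb R^E$ whose net outflow is $\deg(v)/2$ at each $v\ne x$, and $\deg(x)/2-m$ at $x$. These numbers add up to zero and $G$ is connected. So the flows form a translate of the space of circulations.

That space has a basis of integer vectors, given by fundamental cycles. The continuous function
$$\Phi(\xi)=\sum_e\ell_e\,\varphi(\xi_e)$$
is unchanged by adding $m$ times any of them. Hence $\Phi$ attains its minimum at some flow $\xi$. Put $F=\{e:\xi_e\in I\}$.

The set $I$ is closed. So for any circulation $\gamma$ and all small $\varepsilon>0$,
$$0\le\Phi(\xi+\varepsilon\gamma)+\Phi(\xi-\varepsilon\gamma)-2\Phi(\xi)\le\varepsilon^2\Big(\frac m\omega\sum_{e\in F}\ell_e\gamma_e^2-\sum_{e\in E}\ell_e\gamma_e^2\Big). \tag{20}$$

Next we show that $(V,E\setminus F)$ is connected. If it is not, there is a nonempty set $U\subseteq V\setminus\{x\}$ whose $k\ge1$ boundary edges all lie in $F$. The net outflow from $U$ is a signed sum of the $k$ corresponding values $\xi_e$. It is therefore within $k\omega/2<k/2$ of $m\mathbb Z$.

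On the other hand, this outflow equals
$$\sum_{v\in U}\tfrac12\deg(v)=|E(G[U])|+\tfrac12k,$$
which lies in $[k/2,\;m-k/2]$. Its distance from $m\mathbb Z$ is thus at least $k/2$, a contradiction.

Choose a spanning tree $T\subseteq E\setminus F$. Then $F\subseteq E\setminus T$, and (20) gives (7) with $m/\omega$ in place of $m$. There are finitely many spanning trees, so one of them works along a sequence $\omega\to1$. That tree satisfies (7). ∎

**Proof of Theorem 2.** Take $T$ from Lemma 6, and let $g\in\mathbb R^V$. There is a unique circulation $\gamma$ with $\gamma_e=\nabla g_e/\ell_e$ for all $e\notin T$. Write
$$D=\mathcal E_{E\setminus T}(g)=\sum_{e\notin T}\ell_e\gamma_e^2 .$$
By (7), $\sum_{e\in T}\ell_e\gamma_e^2\le(m-1)D$. Circulations are orthogonal to gradients, so the Cauchy–Schwarz inequality gives
$$D=-\sum_{e\in T}\gamma_e\nabla g_e\le\sqrt{(m-1)D}\,\sqrt{\mathcal E_T(g)} .$$
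Hence $D\le(m-1)\mathcal E_T(g)$, and $\mathcal E_E(g)\le m\,\mathcal E_T(g)$. ∎
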